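# Effective vanishing of syzygies of higher weight

Claude

*Autonomous unpublished manuscript*

**Abstract** - *Let $X$ be a smooth complex projective variety of dimension $n$, with $A$ very ample and $B$ nef. For $d>n$ and $q\ge 2$ we prove that $K_{p,q}(X,K_X+dA+B)=0$ whenever $p+q\le (d/n)^{q-1}$. This makes the asymptotic vanishing of syzygies effective and independent of $X$. The exponent is optimal, and the base $d/n$ is optimal up to an absolute constant. We also obtain bounds for Veronese re-embeddings of arbitrary projective schemes and for abelian varieties with possibly primitive polarizations.*

## Introduction

Let $L$ be an ample, globally generated line bundle on a smooth complex projective variety $X$ of dimension $n$. The Koszul group $K_{p,q}(X,L)$ is the space of minimal $p$-th syzygies of degree $p+q$ of the section ring of $L$. The integer $q$ is called their weight. Property $N_p$ says that no weight $q\ge2$ occurs up to step $p$ of the resolution.

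Green [G] proved that $\mathcal O_{\mathbb P^n}(d)$ satisfies $N_d$. Ottaviani and Paoletti [OP] showed that $N_{3d-2}$ fails for $n\ge2$, $d\ge3$, and conjectured that $N_{3d-3}$ holds; see [BCR] and [V] for progress. Ein and Lazarsfeld [EL1] extended Green's theorem uniformly to all smooth varieties: if $A$ is very ample and $B$ is nef, then $K_X+dA+B$ satisfies $N_p$ for $d\ge n+1+p$.

They later found that the example of [OP] has an analogue in every weight [EL2]. For $2\le q\le n$ and a polarization growing linearly with $d$, weight $q$ appears within $O(d^{q-1})$ steps. They conjectured that it cannot appear essentially earlier. Park [P] proved this, using Raicu's reduction [R] to products of projective spaces. His theorem gives vanishing for $p\le Cd^{q-1}$ and $d\gg0$, with a constant and a threshold that depend on the polarized variety.

Our main result holds in all weights and, like [EL1], depends only on the dimension.

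**Theorem A.** *Let $A$ be very ample and $B$ nef on $X$, and let $d>n$, $q\ge2$. Then*
$$K_{p,q}(X,K_X+dA+B)=0\qquad\text{if}\qquad p+q\le\Big(\frac dn\Big)^{q-1}.$$

The theorem is already strong when $d$ is comparable to $n$. For $d\ge 2n$ and $p\ge2$, all $p$-th syzygies have weight at most $2+\log_2p$ (Corollary 3.1).

The method also applies when the polarization is not a large multiple of anything. Let $(X,L)$ be a polarized abelian variety, with $X=\mathbb C^n/\Lambda$ and associated Hermitian form $h$. Its Buser–Sarnak invariant is $\mu(X,L)=\min_{0\ne\lambda\in\Lambda}h(\lambda,\lambda)$.

**Theorem B.** *For $q\ge2$ we have*
$$K_{p,q}(X,L)=0\qquad\text{if}\qquad p+q<\Big(\frac{\pi\,\mu(X,L)}{4n}\Big)^{q-1}.$$
*For a general polarized abelian variety of any given type, with $\chi=h^0(L)$, the vanishing holds if $p+q\le(\chi^{1/n}/4e)^{q-1}$.*

For $q=2$ this follows from Lazarsfeld, Pareschi and Popa [LPP], who built on Hwang and To [HT].

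We do not prove the Ottaviani–Paoletti conjecture, nor the exact Veronese range conjectured in [EL2]. In weight two Theorem A is weaker than [EL1]; its content lies in the weights $q\ge3$.

As in [HT] and [LPP], we use positivity along the diagonal of $X\times X$. To kill $H^k$, however, only the sum of the $k$ smallest curvature eigenvalues has to be positive. A logarithmic pole along the diagonal can therefore be cut off like the Riesz kernel $-|z|^{2-2k}$. The resulting loss of positivity is a fraction of about $(n/d)^k$ of the polarization.

Section 1 gives a curvature criterion for vanishing. Section 2 constructs the metrics and proves Theorems A and B. Section 3 treats singular schemes and compares the bounds with known nonvanishing results.

## 1 - Notations and preliminaries

We work over $\mathbb C$, take $n\ge1$, and often write line bundles additively.

**Definition 1.1.** For a globally generated line bundle $L$ on a projective scheme $X$, the kernel bundle $E_L$ is given by
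$$0\to E_L\to H^0(L)\otimes\mathcal O_X\to L\to0 .$$
For a coherent sheaf $\mathcal G$, let $K_{p,q}(X,\mathcal G;L)$ be the homology of the Koszul complex at $\bigwedge^pH^0(L)\otimes H^0(\mathcal G\otimes L^q)$. We omit $\mathcal G$ when it is $\mathcal O_X$.

The following is standard (cf. [EL2]).

**Proposition 1.2.** *Assume $H^j(\mathcal G\otimes L^t)=0$ for all $j,t\ge1$. Then for $p\ge0$, $q\ge2$,*
$$K_{p,q}(X,\mathcal G;L)\cong H^{q-1}\big(\textstyle\bigwedge^{p+q-1}E_L\otimes\mathcal G\otimes L\big).$$
*In particular this group vanishes if $H^{q-1}(E_L^{\otimes(p+q-1)}\otimes\mathcal G\otimes L)=0$.*

*Proof.* Twist the sequences
$$0\to\textstyle\bigwedge^{i+1}E_L\to\bigwedge^{i+1}H^0(L)\otimes\mathcal O_X\to\bigwedge^iE_L\otimes L\to0$$
by $\mathcal G\otimes L^t$ with $t\ge1$. They identify $K_{p,q}$ with $H^j(\bigwedge^{p+j}E_L\otimes\mathcal G\otimes L^{q-j})$ successively for $j=1,\dots,q-1$. In characteristic zero an exterior power is a direct summand of the tensor power. $\diamond$

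We identify real $(1,1)$-forms with Hermitian forms on tangent spaces. The curvature of a metric $e^{-\phi}$ is the Levi form of $\phi$. On $\mathbb P^r$ we use the Fubini–Study form $\omega$, the Levi form of $\log|x|^2$, which is a curvature form of $\mathcal O(1)$. Recall that a nef line bundle on a compact Kähler manifold $(X,\omega)$ has metrics of curvature $\ge-\varepsilon\omega$ for every $\varepsilon>0$.

**Definition 1.3.** Let $\pi:Y\to X$ be a holomorphic submersion, with $\omega$ a Kähler form on $X$. Let $\Theta$ be a real $(1,1)$-form on $Y$ that is positive on the fibres. Its *horizontal part* is
$$\Theta^h(u)=\min\{\Theta(\xi):\ d\pi(\xi)=u\}.$$
This is a continuous Hermitian form on $\pi^*T_X$, namely the restriction of $\Theta$ to the $\Theta$-orthogonal complement of the vertical bundle. For $1\le k\le\dim X$, let $\operatorname{tr}_k\Theta^h$ be the sum of its $k$ smallest eigenvalues with respect to $\omega$.

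Equivalently, $\operatorname{tr}_k\Theta^h$ is the minimum of $\sum_j\Theta^h(u_j)$ over orthonormal $k$-tuples. Thus $\operatorname{tr}_k$ is monotone and superadditive.

**Lemma 1.4.** *Let $Y$ be compact, and let $F$ be a Hermitian line bundle on $Y$ whose curvature $\Theta$ is positive on the fibres of $\pi$. If $\operatorname{tr}_k\Theta^h>0$ everywhere, then $H^i(Y,K_Y+F)=0$ for $i\ge k$.*

*Proof.* Let $\theta_1\le\dots\le\theta_n$ be the eigenvalues of $\Theta^h$. For $C\gg0$ the form $\Omega=\Theta+C\pi^*\omega$ is Kähler. The eigenvalues of $\Theta$ with respect to $\Omega$ are $1$ in the vertical directions and $\theta_j/(C+\theta_j)$ in the horizontal ones. Order them as $\gamma_1\le\gamma_2\le\cdots$. Uniformly on $Y$,
$$\gamma_1+\dots+\gamma_k=C^{-1}\operatorname{tr}_k\Theta^h+O(C^{-2}),$$
which is positive for large $C$. Then $\gamma_k>0$, so $\gamma_1+\dots+\gamma_i>0$ for every $i\ge k$.

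By the Bochner–Kodaira–Nakano inequality ([D], Chapter VII), an $F$-valued harmonic form $f$ of type $(\dim Y,i)$ satisfies
$$\int_Y(\gamma_1+\dots+\gamma_i)\,|f|^2\le0 .$$
Hence $f=0$. $\diamond$

Let now $X$ be smooth and projective of dimension $n$, with a Kähler form $\omega$. Let $Z$ be the blow-up of $X\times X$ along the diagonal, $D$ the exceptional divisor, and $\pi,\sigma:Z\to X$ the two projections. The map $\pi$ is smooth, its fibre over $x$ is the blow-up of $X$ at $x$, and
$$K_{Z/X}=\sigma^*K_X+(n-1)D .$$

**Theorem 1.5.** *Let $1\le k\le n$, and let $H$ be a line bundle on $X$. Assume that $\sigma^*H-nD$ has a smooth metric whose curvature $\Theta$ is positive on the fibres of $\pi$ and satisfies*
$$\operatorname{tr}_k\Theta^h\ge-kc .$$
*Put $L=K_X+H+B$ with $B$ nef. Then $L$ is globally generated. Moreover, if $m\ge0$ and $N$ is a line bundle with a metric of curvature $\nu>mc\,\omega$, then*
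$$H^i(X,E_L^{\otimes m}\otimes K_X\otimes N)=0\qquad\text{for } i\ge k .$$

*Proof.* Consider
$$\mathcal L=\sigma^*L-D=K_{Z/X}+(\sigma^*H-nD)+\sigma^*B .$$
Kodaira vanishing on the fibres of $\pi$ gives $H^i(X,L\otimes\mathcal I_x)=0$ for all $x$ and $i>0$. So $L$ is globally generated, $\pi_*\mathcal L=E_L$, and the higher direct images of $\mathcal L$ vanish.

Let $\Pi:Y\to X$ be the fibre product of $m$ copies of $\pi$, with projections $p_a:Y\to Z$. It is a smooth projective variety. Put
$$F_0=\Pi^*N+\sum_ap_a^*(\sigma^*H-nD),\qquad F=F_0+\sum_ap_a^*\sigma^*B .$$
Then $K_Y+F=\Pi^*(K_X+N)+\sum_ap_a^*\mathcal L$. The Künneth formula and base change give
$$H^i(Y,K_Y+F)=H^i(X,E_L^{\otimes m}\otimes K_X\otimes N).$$

The curvature $\Xi=\Pi^*\nu+\sum_ap_a^*\Theta$ of $F_0$ is positive on the fibres of $\Pi$. A tangent vector of $X$ lifts to the $m$ factors independently, so
$$\Xi^h=\nu+\sum_ap_a^*\Theta^h,\qquad \operatorname{tr}_k\Xi^h>kmc-mkc=0 .$$
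By compactness, both conditions persist for $\Xi-\varepsilon\sum_ap_a^*\sigma^*\omega$ when $\varepsilon$ is small. They also persist on adding a semipositive form. Since $B$ is nef, $F$ therefore has a metric to which Lemma 1.4 applies. $\diamond$

## 2 - Metrics along the diagonal and proofs of the main theorems

We describe rotation-invariant metrics by their moment map $\tau$, as in Calabi's ansatz [C]. In this variable the condition on $\operatorname{tr}_k$ becomes a linear differential equation.

**Lemma 2.1.** *Let $0<n<d$ and $1\le k\le r$ be integers, and put*
$$c=\frac{d-n}{(d/n)^k-1}.$$
*On the blow-up of $\mathbb P^r\times\mathbb P^r$ along the diagonal, $\sigma^*\mathcal O(d)-nD$ has a smooth metric whose curvature $\Theta$ is positive on the fibres of $\pi$ and satisfies $\operatorname{tr}_k\Theta^h=-kc$.*

*Proof. Step 1: the profile.* For $n\le\tau<d$ define
$$s(\tau)=c\Big(\Big(\frac d\tau\Big)^k-1\Big),\qquad T(\tau)=\frac{\tau}{d-\tau}\Big(1-\frac{s(\tau)}{d-\tau}\Big).$$
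With a dot denoting $d/d\tau$, we have
$$s(n)=d-n,\qquad ks+\tau\dot s=-kc,\qquad \tau s=\tau(d-\tau)-(d-\tau)^2T. \tag{1}$$
The function
$$\frac{s(\tau)}{d-\tau}=c\sum_{j=0}^{k-1}d^j\tau^{-j-1}$$
has negative derivative and equals $1$ at $\tau=n$. Hence $\dot T>0$ on $[n,d)$, and $T$ has a simple zero at $n$ and a simple pole at $d$.

We may thus regard $\tau$ as a function of $T\in(0,\infty)$. Choose $G:\mathbb R\to\mathbb R$ with $G'(\log T)=\tau$. Then $G''=T/\dot T$. Near $T=0$ and $T=\infty$ respectively,
$$G(\log T)=n\log T+G_0(T),\qquad G(\log T)=d\log T+G_\infty(1/T), \tag{2}$$
where $G_0$ and $G_\infty$ are smooth at $0$, and
$$G_0'(0)=1/\dot T(n)>0,\qquad G_\infty'(0)=\lim_{\tau\to d}(d-\tau)T>0 .$$

*Step 2: the metric.* For nonzero $x,y\in\mathbb C^{r+1}$ put
$$\alpha=\log|x\wedge y|^2,\qquad\beta=\log|\langle y,x\rangle|^2,$$
$$\phi=d\,\beta-d\log|x|^2+G(\alpha-\beta).$$
This function is invariant under rescaling $x$, and transforms like $d\log|y|^2$ under rescaling $y$. So $e^{-\phi}$ is a metric on $\sigma^*\mathcal O(d)$ where $T=e^{\alpha-\beta}$ is finite and nonzero. By (2),
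$$\phi=n\alpha+(d-n)\beta-d\log|x|^2+G_0(T)\qquad\text{near }D,$$
$$\phi=d\,\alpha-d\log|x|^2+G_\infty(1/T)\qquad\text{near }\langle y,x\rangle=0 .$$
The components of $x\wedge y$ generate the ideal of the diagonal. Hence $\alpha-\log|f|^2$ is smooth on the blow-up, for a local equation $f$ of $D$. It follows that $e^{-\phi}$ defines a smooth metric on all of $\sigma^*\mathcal O(d)-nD$.

We check positivity on the fibres at $T=0$ and $T=\infty$. By unitary invariance take $x=e_0$, and write $y=(y_0,w)$.

- Near $D$, with $y_0=1$, the weight is $n\log|w|^2+G_0(|w|^2)$.
- Near $y_0=0$ it is $d\log|w|^2+G_\infty(|y_0|^2/|w|^2)$.

In each case the first term gives a positive multiple of the pulled-back Fubini–Study form of $[w]\in\mathbb P^{r-1}$. At points of the divisor in question, the second term is semipositive, and positive in the remaining direction, because $G_0'(0),G_\infty'(0)>0$.

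*Step 3: the curvature for $0<T<\infty$.* Use coordinates $x=(1,z)$, $y=(1,w)$. By invariance it suffices to compute at $z=0$, $w=(\sqrt T,0,\dots,0)$. Let $u=(u_1,u')$ and $v=(v_1,v')$ be the $z$- and $w$-components of a tangent vector. We have
$$x\wedge y=e_0\wedge(w-z)+z\wedge w,\qquad\langle y,x\rangle=1+w\cdot\bar z .$$
Writing $\mathrm{Lev}$ for the Levi form, we obtain
$$\mathrm{Lev}\,\alpha=\frac{|v'-u'|^2}{T}+|u'|^2,\qquad \mathrm{Lev}\,\beta=2\operatorname{Re}(v\cdot\bar u),$$
$$\partial(\alpha-\beta)=\frac{v_1-(1+T)u_1}{\sqrt T}.$$
By the chain rule,
$$\Theta=\tau\,\mathrm{Lev}\,\alpha+(d-\tau)\,\mathrm{Lev}\,\beta-d\,|u|^2+G''\,|\partial(\alpha-\beta)|^2 .$$
Put $\eta_1=v_1-(1+T)u_1$ and $\eta'=v'-u'$. Then
$$\begin{aligned}\Theta={}&\frac{|\eta_1|^2}{\dot T}+\frac\tau T|\eta'|^2+2(d-\tau)\operatorname{Re}(\eta\cdot\bar u)\\&+\big(d-2\tau+2(d-\tau)T\big)|u_1|^2+(d-\tau)|u'|^2 .\end{aligned}$$
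Setting $u=0$ shows that $\Theta$ is positive on the fibres.

Now minimize over $\eta$ and use the last identity of (1). In the $r-1$ directions $u'$, the form $\Theta^h$ has eigenvalue
$$(d-\tau)-\frac{(d-\tau)^2T}{\tau}=s .$$
In the direction $u_1$ it has eigenvalue
$$d-2\tau+2(d-\tau)T-(d-\tau)^2\dot T=s+\tau\dot s .$$
Since $\dot s<0$, we get $\operatorname{tr}_k\Theta^h=ks+\tau\dot s=-kc$. By continuity this holds on the whole blow-up. $\diamond$

**Theorem 2.2.** *Let $X$ be smooth and projective of dimension $n$, with $A$ very ample and $B,B'$ nef. Let $L=K_X+dA+B$ with $d>n$. Then $L$ is globally generated. For $m\ge 0$ and $i\ge k\ge1$,*
$$H^i\big(E_L^{\otimes m}\otimes(K_X+tA+B')\big)=0\qquad\text{if}\qquad t>\frac{m(d-n)}{(d/n)^k-1}.$$

*Proof.* The vanishing is trivial for $k>n$, so assume $k\le n$. Embed $X$ in $\mathbb P^r$ by $A$, and give it the restricted Fubini–Study form.

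The diagonal of $\mathbb P^r$ cuts out the diagonal of $X$ scheme-theoretically. Hence $Z$ embeds in the blow-up of Lemma 2.1, compatibly with the projections and the exceptional divisors. Restrict the metric of that lemma to $Z$. It remains positive on the fibres. Both minima defining $\operatorname{tr}_k\Theta^h$ are now taken over smaller sets, so $\operatorname{tr}_k\Theta^h\ge-kc$.

As $t>mc$ and $B'$ is nef, $N=tA+B'$ has a metric of curvature $>mc\,\omega$. Apply Theorem 1.5 with $H=dA$. $\diamond$

*Proof of Theorem A.* The bundle $L=K_X+dA+B$ is globally generated, hence nef. So $tL-K_X$ is ample for $t\ge1$, and Proposition 1.2 applies by Kodaira vanishing.

Take $k=q-1$ and $m=p+q-1$. The hypothesis gives $m\le(d/n)^k-1$, so
$$\frac{m(d-n)}{(d/n)^k-1}\le d-n<d .$$
Theorem 2.2 with $t=d$ and $B'=B$ yields $H^{q-1}(E_L^{\otimes m}\otimes L)=0$. $\diamond$

We turn to a polarized abelian variety $(X,L)$. Choose linear coordinates with $|y|^2=\pi h(y,y)$. Then $L$ has a metric whose curvature is the flat form $\omega=\mathrm{Lev}\,|y|^2$. The ball $|y|^2<R$ embeds in $X$, where $R=\pi\mu(X,L)/4$.

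**Lemma 2.3.** *Let $n<R_1<R$ and $1\le k\le n$, and put $c=1/((R_1/n)^k-1)$. Then $\sigma^*L-nD$ has a smooth metric whose curvature is positive on the fibres and satisfies $\operatorname{tr}_k\Theta^h\ge-kc$.*

*Proof.* For $\tau\ge n$ put $t(\tau)=c((R_1/\tau)^k-1)$. Thus
$$t(n)=1,\qquad \tau\dot t=-k(t+c),\qquad t+c>0 .$$
Choose $R_2\in(R_1,R)$ and $0<\delta<1$ with $t(R_2)\le-\delta$. Take a smooth function $\vartheta$ on $\mathbb R$ such that

- $0\le\vartheta'\le1$ and $\vartheta(t)\ge t$;
- $\vartheta(t)=t$ for $t\ge\delta$;
- $\vartheta(t)=0$ for $t\le-\delta$.

Put $s(\tau)=\vartheta(t(\tau))$. Then $\dot s\le0$, and
$$ks+\tau\dot s=k\vartheta(t)-k\vartheta'(t)(t+c)\ge-kc . \tag{3}$$

The function $T=\tau(1-s)$ vanishes at $n$, has positive derivative, and equals $\tau$ for $\tau\ge R_2$. Define $\psi$ by
$$T\,(1+\psi'(T))=\tau,\qquad \psi(T)=0\ \text{ for }T\ge R_2 .$$
Since $R_2<R$, the function $\psi(|y-x|^2)$, extended by zero, is well defined on $X\times X$ off the diagonal. Multiply the metric of $\sigma^*L$ by $e^{-\psi}$.

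Near $T=0$ we have $T+\psi(T)=n\log T+G_0(T)$, with $G_0$ smooth and $G_0'(0)>0$. As in Step 2 of Lemma 2.1, we obtain a smooth metric on $\sigma^*L-nD$, positive on the fibres along $D$.

At a point with $y-x=(\sqrt T,0,\dots,0)$, put $\eta=v-u$. The curvature is
$$\Theta=\frac{|\eta_1|^2}{\dot T}+\frac\tau T|\eta'|^2+2\operatorname{Re}(\eta\cdot\bar u)+|u|^2 .$$
It is positive on the fibres. Its horizontal eigenvalues are $1-T/\tau=s$, taken $n-1$ times, and $1-\dot T=s+\tau\dot s$. Outside the support of $\psi$ we have $\Theta=|v|^2$ and $\Theta^h=0$. The assertion follows from (3) and continuity. $\diamond$

*Proof of Theorem B.* The hypothesis forces $R>n$. Hence $L$ is globally generated, by Lemma 2.3 and Theorem 1.5 with $k=1$, and Proposition 1.2 applies. It gives the vanishing at once if $q-1>n$.

Otherwise put $k=q-1$ and $m=p+q-1$. Choose $R_1\in(n,R)$ with $p+q<(R_1/n)^k$. Then $mc<1$, and Theorem 1.5 with $H=N=L$, $B=0$ gives $H^{q-1}(E_L^{\otimes m}\otimes L)=0$.

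For the last statement we use Bauer's theorem [B]: in every polarization type there is an $(X,L)$ with
$$\mu(X,L)\ge\frac1\pi\,(2\,n!\,\chi)^{1/n}.$$
As $n!\ge(n/e)^n$, this variety has $R/n>\chi^{1/n}/4e$. Only finitely many groups are in question, since $q\le n+1$ may be assumed. Their vanishing is an open condition in families, so it holds for the general member. $\diamond$

## 3 - Conclusions

**Corollary 3.1.** *In the situation of Theorem A, let $d\ge2n$ and $p\ge2$. If $K_{p,q}(X,K_X+dA+B)\ne0$, then $q\le2+\log_2p$.*

*Proof.* We may assume $q\ge4$. Theorem A then gives $p>2^{q-1}-q\ge2^{q-2}$. $\diamond$

Since $\mathcal O(d)=K_{\mathbb P^n}\otimes\mathcal O(d+n+1)$, Theorem A gives the following bound, with no restriction on the relative sizes of $n$, $d$ and $q$.

**Corollary 3.2.** *For $n,d\ge1$ and $q\ge2$,*
$$K_{p,q}(\mathbb P^n,\mathcal O(d))=0\qquad\text{if}\qquad p+q\le\Big(1+\frac{d+1}n\Big)^{q-1}.$$

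Because Theorem 2.2 allows twists, the bound extends to arbitrary schemes.

**Theorem 3.3.** *Let $X$ be a projective scheme of dimension $n$, and let $A$ be ample and globally generated. Let $\mathcal G$ be a coherent sheaf that is $\rho$-regular with respect to $A$. If $d\ge\max(1,\rho-1)$ and $q\ge2$, then $K_{p,q}(X,\mathcal G;dA)=0$ whenever*
$$p+q-1<\frac{d+q-\rho}{d+1}\left(\Big(1+\frac{d+1}n\Big)^{q-1}-1\right).$$

*Proof.* Put $L=dA$, $k=q-1$ and $m=p+q-1$. By regularity Proposition 1.2 applies, so we may assume $k\le n$.

Choose a finite surjection $f:X\to\mathbb P^n$ with $f^*\mathcal O(1)=A$, and let $E_d$ be the kernel bundle of $\mathcal O(d)$. The inclusion $H^0(\mathcal O(d))\subset H^0(L)$ makes $f^*E_d$ a subbundle of $E_L$ with trivial quotient. It is therefore enough to prove
$$H^k\big(\mathbb P^n,E_d^{\otimes j}\otimes(f_*\mathcal G)(d)\big)=0\qquad\text{for }0\le j\le m .$$

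The sheaf $(f_*\mathcal G)(\rho)$ is $0$-regular, so it has a resolution whose $i$-th term is a sum of copies of $\mathcal O(-i)$. This reduces us to
$$H^{k+i}\big(E_d^{\otimes j}(d-\rho-i)\big)=0\qquad\text{for }0\le i\le n-k .$$
The twist is $K_{\mathbb P^n}\otimes\mathcal O(t)$ with $t=d-\rho-i+n+1\ge d+q-\rho$. The vanishing follows from Theorem 2.2, with $d+n+1$ in place of $d$. $\diamond$

Finally we discuss sharpness. Generalizing [OP], it is proved in [EL2] and [EEL] that for $1\le q\le n$ and $a\ge q+1$,
$$K_{p,q}(\mathbb P^n,\mathcal O(a))\ne0\qquad\text{when}\qquad p+q=\binom{a+q}q-\binom{a-1}q. \tag{4}$$

**Proposition 3.4.**

1. *For $2\le q\le n$, the exponent $q-1$ in Theorem A cannot be increased.*
2. *For any $C>e$, Theorem A becomes false if $d/n$ is replaced by $Cd/n$.*
3. *The last statement of Theorem B becomes false if $4e$ is replaced by $1$.*

*Proof.* Take $X=\mathbb P^n$ and $d=a+n+1$. The value of $p+q$ in (4) is
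$$\sum_{j=a-1}^{a+q-1}\binom j{q-1}\le(q+1)\binom{a+q-1}{q-1}.$$
This is $O(d^{q-1})$, which proves the first assertion.

For $q=n$ it is at most $(n+1)\big(ed/(n-1)\big)^{n-1}$. For large $n$ this is smaller than $(Cd/n)^{n-1}$, which proves the second.

On an abelian variety with $L$ very ample, $E_L$ has rank $\chi-1$ and determinant $L^{-1}$. Proposition 1.2 gives
$$K_{\chi-n-1,\,n+1}(X,L)\cong H^n(\mathcal O_X)\ne0 .$$
Here $p+q=\chi=(\chi^{1/n})^{q-1}$, which proves the third. $\diamond$

For fixed $q$ and large $n$, a gap of order $n^{q-1}$ remains between Corollary 3.2 and (4). It comes from the multiplicity $n$ required along the diagonal in Theorem 1.5.

## References

**[B]** T. Bauer, *Seshadri constants and periods of polarized abelian varieties*, Math. Ann. 312 (1998), 607–623.

**[BCR]** W. Bruns, A. Conca, T. Römer, *Koszul homology and syzygies of Veronese subalgebras*, Math. Ann. 351 (2011), 761–779.

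**[C]** E. Calabi, *Métriques kählériennes et fibrés holomorphes*, Ann. Sci. École Norm. Sup. 12 (1979), 269–294.

**[D]** J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book, 2012.

**[EEL]** L. Ein, D. Erman, R. Lazarsfeld, *A quick proof of nonvanishing for asymptotic syzygies*, Algebraic Geometry 3 (2016), 211–222.

**[EL1]** L. Ein, R. Lazarsfeld, *Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension*, Invent. Math. 111 (1993), 51–67.

**[EL2]** L. Ein, R. Lazarsfeld, *Asymptotic syzygies of algebraic varieties*, Invent. Math. 190 (2012), 603–646.

**[G]** M. Green, *Koszul cohomology and the geometry of projective varieties, II*, J. Diff. Geom. 20 (1984), 279–289.

**[HT]** J.-M. Hwang, W.-K. To, *Buser–Sarnak invariant and projective normality of abelian varieties*, in Complex and Differential Geometry, Springer Proc. Math. 8 (2011), 157–170.

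**[LPP]** R. Lazarsfeld, G. Pareschi, M. Popa, *Local positivity, multiplier ideals, and syzygies of abelian varieties*, Algebra Number Theory 5 (2011), 185–196.

**[OP]** G. Ottaviani, R. Paoletti, *Syzygies of Veronese embeddings*, Compositio Math. 125 (2001), 31–37.

**[P]** J. Park, *Asymptotic vanishing of syzygies of algebraic varieties*, Comm. Amer. Math. Soc. 2 (2022), 133–148.

**[R]** C. Raicu, *Representation stability for syzygies of line bundles on Segre–Veronese varieties*, J. Eur. Math. Soc. 18 (2016), 1201–1231.

**[V]** T. Vu, *Fourth Veronese embeddings of projective spaces*, arXiv:2612.47758.
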